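\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\ac}{{\rm ac}}
\newcommand{\LB}{{\rm LB}}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Conductance and absolutely continuous spectrum\\ of disordered samples in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
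\maketitle

\begin{quote}
\noindent{\bf Abstract.} We study the Anderson model $h=-\Delta+w+g$ on $\ell^2(\zz^d)$, where $w$ is a bounded potential and $g$ is Gaussian white noise of arbitrary strength. One reservoir is attached to the center of a cube and another to its boundary. We prove that, almost surely and for almost every energy, the Landauer-B\"uttiker conductance stays away from zero as the cube grows if the energy lies in the essential support of the absolutely continuous spectrum, and tends to zero otherwise. For deterministic potentials this statement is false already in one dimension. The proof rests on a Harnack inequality: up to constants independent of the volume, averaging over the disorder has the same effect as absorption. The method also shows that the averaged Green function decays almost exponentially and that the density of states is infinitely differentiable, in every dimension, at every energy and at every disorder strength.
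\end{quote}

\section{Introduction}

There are two standard ways of saying that a one-particle Hamiltonian $h$ conducts at a given energy.
\begin{enumerate}[(A)]
\item A piece of the medium, connected to electronic reservoirs, has a conductance which does not vanish as its size goes to infinity.
\item The energy belongs to the absolutely continuous spectrum of $h$.
\end{enumerate}
Bruneau, Jak\v si\'c, Last and Pillet \cite{BJLP} proved that (A) and (B) agree for every discrete Schr\"odinger operator on the half-line, provided the conductance is averaged over an interval of energies. This is the content of their Conjectures I and II. A stronger conjecture, which goes back to \cite{BJP} and is called the ACET Conjecture in \cite{BJLP2}, asks that (A) and (B) agree at almost every single energy. It is equivalent to the Schr\"odinger Conjecture, which was disproved by Avila \cite{Av}.

These results are one-dimensional, and they rely on the expression of the conductance through a $2\times2$ transfer matrix. The physical question behind them concerns disordered solids in dimension three. There a sample of size $L$ has of order $L^{d-1}$ boundary channels, and nothing obvious prevents a fixed type of lead from being more and more mismatched with the waves that carry the current. We show that disorder prevents it. As a result the strong conjecture holds for the Gaussian Anderson model in every dimension.

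Let $|x|$ be the sup norm on $\zz^d$, write $x\sim y$ for nearest neighbors, and set $(\Delta\psi)(x)=\sum_{y\sim x}\psi(y)$. We consider
\[
h=-\Delta+w+g
\]
on $\ell^2(\zz^d)$. Here $w$ is an arbitrary bounded real potential, and the $g(x)$ are independent centered Gaussian variables of variance $\lambda^2>0$. We write $G(z)=(h-z)^{-1}$ and denote by $\Sigma_\ac$ the essential support of the absolutely continuous spectrum ${\rm sp}_\ac(h)$.

The sample is the cube $\Lambda_L=\{x:|x|\le L\}$, $L\geq1$. The left reservoir is attached to the origin. The right reservoir consists of identical leads, one for each site of $\partial\Lambda_L=\{x:|x|=L\}$. The leads are arbitrary but fixed, and $\Sigma_{l}$, $\Sigma_r$ are the essential supports of their absolutely continuous spectra. We denote by $\cD_\LB(L,E)$ the Landauer-B\"uttiker spectral density and by $G_\LB(L,\mu_l,\mu_r)$ its mean over $(\mu_l,\mu_r)$. Finally, $\cD_\infty(E)$ is the density of the current from the left reservoir into the infinite medium. Formulas are given in Section~\ref{sec:LB}.

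\begin{theorem}\label{main}
Let $d\ge1$ and $\lambda>0$. For Lebesgue a.e.\ $E\in\Sigma_l\cap\Sigma_r$ there is a non-random constant $C(E)$ such that, almost surely,
\begin{equation}\label{eq:main}
\frac{\cD_\infty(E)}{C(E)}\le\liminf_{L\to\infty}\cD_\LB(L,E)\le\limsup_{L\to\infty}\cD_\LB(L,E)\le C(E)\,\cD_\infty(E).
\end{equation}
Consequently, the following statements hold with probability one.
\begin{enumerate}[{\rm (1)}]
\item Up to sets of Lebesgue measure zero,
\[
\Big\{E:\liminf_{L\to\infty}\cD_\LB(L,E)>0\Big\}=\Big\{E:\limsup_{L\to\infty}\cD_\LB(L,E)>0\Big\}=\Sigma_\ac\cap\Sigma_l\cap\Sigma_r .
\]
\item For every interval $(\mu_l,\mu_r)$ contained in $\Sigma_l\cap\Sigma_r$ up to a null set, and every sequence $L_k\to\infty$,
\[
{\rm sp}_\ac(h)\cap(\mu_l,\mu_r)=\emptyset\quad\Longleftrightarrow\quad\lim_{k\to\infty}G_\LB(L_k,\mu_l,\mu_r)=0 .
\]
\end{enumerate}
\end{theorem}

The mechanism behind Theorem~\ref{main} is that a Gaussian medium absorbs the coherent part of any wave which enters it. Our second result expresses this in terms of the averaged resolvent $\cG(z)=\EE\,G(z)$.

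\begin{theorem}\label{dos}
Let $d\ge1$, $\lambda>0$ and $E_0>0$. The following bounds hold for $\Im z>0$, $|z|\le E_0$, with constants that depend on $w$ only through an upper bound on $\|w\|_\infty$.
\begin{enumerate}[{\rm (1)}]
\item $\|\cG(z)\|\le C$ and $\Im\cG(z)\ge C^{-1}$, as operators on $\ell^2(\zz^d)$.
\item For every $n\ge0$ and $\delta\in(0,1)$,
\[
|\partial_z^n\cG(x,y;z)|\le C_{n,\delta}\,\exp\big(-|x-y|^{1-\delta}\big).
\]
\end{enumerate}
In particular, the averaged spectral measure of each $\delta_x$ has a strictly positive density of class $C^\infty(\rr)$. For $w=0$ this is the density of states of the Gaussian Anderson model.
\end{theorem}

{\bf Remark 1.} By conditioning, $w$ may be random, provided it is uniformly bounded and independent of $g$. Both theorems therefore cover i.i.d.\ potentials whose law is any compactly supported measure convolved with a Gaussian of arbitrarily small variance.

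{\bf Remark 2.} In \cite{BJLP2} the one-dimensional theorem is applied to an arbitrary Hamiltonian through its Jacobi matrix. The sample is then not a region of space. Criteria for absolutely continuous spectrum in terms of higher-dimensional transfer matrices are given in \cite{Sa,BST}. We know of no earlier characterization of $\Sigma_\ac$ by the conductance of cubes with fixed leads.

{\bf Remark 3.} Wegner \cite{We} proved that the density of states is bounded. Smoothness is known in one dimension \cite{ST,CK}, on strips \cite{KS}, at large disorder or large energy \cite{CFS,BCKP}, and in the region of localization \cite{DKM}. For Cauchy disorder the average can be computed exactly \cite{Ll}. For Gaussian band matrices of large width in $d=3$, see \cite{DPS}. To our knowledge, smoothness for the Gaussian Anderson model at weak disorder in $d\ge3$ was an open problem. Part (1) of Theorem~\ref{dos} extends Wegner's bound from the vectors $\delta_x$ to all unit vectors, however spread out. For $w=0$ it says that every plane wave has a finite lifetime.

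{\bf Remark 4.} The proof has three ingredients. The first is the representation of a disorder average as a matrix element of a non-random operator on a larger space, which is the augmented space formalism of \cite{Mo}. We work with the variables $p_x$ conjugate to the $g(x)$, which record the time spent at $x$. Their monotonicity was used for spectral averaging by Howland \cite{Ho}.

The second ingredient is new. We absorb the particle at $x$ only when $|p_x|$ exceeds a threshold $\tau$. This changes the single-site law by an amount of order $\e^{-c\tau^2}$. Yet we prove that it absorbs the wave at a rate at least $\e^{-C\tau}$, whatever happens far from $x$ (Proposition~\ref{observ}). The gap between these two rates yields the Harnack inequality (Proposition~\ref{harnack}). That inequality is a substitute for Lloyd's identity \cite{Ll}, by which a Cauchy potential averages to an imaginary one. For recent work on the Cauchy case see \cite{Sab}.

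The third ingredient is the martingale convergence theorem, applied to the reflection coefficient at the left contact.

{\bf Remark 5.} The results have the following limits. They do not decide whether $\Sigma_\ac$ is empty. The proof needs a Gaussian component, so it does not cover the uniform law, for which the preprints \cite{OA1,OA2} establish absolutely continuous spectrum at weak disorder in $d\ge3$ and pure point spectrum in $d=2$. We do not treat the Thouless conductance. We do not obtain $\delta=0$ in Theorem~\ref{dos}, nor analyticity of the density of states.

\medskip
Section~\ref{sec:LB} recalls the Landauer-B\"uttiker formula. Section~\ref{sec:loc} contains the absorption estimate and Section~\ref{sec:harnack} the Harnack inequality. Theorems~\ref{main} and \ref{dos} are proved in Sections~\ref{sec:main} and \ref{sec:dos}. Inner products are antilinear in the first argument. Unless stated otherwise, $z$ satisfies $\Im z>0$ and $|z|\le E_0$, and $C,c$ are positive constants which depend only on $d$, $\lambda$, $E_0$ and a bound on $\|w\|_\infty$.

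\section{The Landauer-B\"uttiker formula}\label{sec:LB}

\subsection{Finite samples}

We use the electronic black box model of \cite{BJLP}, with several right leads. Let $h_L$ be the restriction of $h$ to $\Lambda_L$ with Dirichlet boundary condition. A lead is a triple consisting of a Hilbert space, a Hamiltonian $h_{l/r}$ and a unit vector $\psi_{l/r}$. It is attached to a site $y$ by the term $\kappa(|\psi_{l/r}\ra\la\delta_y|+|\delta_y\ra\la\psi_{l/r}|)$, where $\kappa\ne0$ is real. Set
\[
\sigma_{l/r}=\kappa^2\la\psi_{l/r},(h_{l/r}-E-\i0)^{-1}\psi_{l/r}\ra,\qquad\Gamma_{l/r}=\Im\sigma_{l/r}.
\]
We take $\Sigma_{l/r}$ to be the set of $E$ for which this limit exists, is finite, and $\Gamma_{l/r}>0$.

Fix $E\in\Sigma_l\cap\Sigma_r$. Eliminating the leads gives the matrix
\[
h_L^{\rm op}=h_L-\sigma_l1_{\{0\}}-\sigma_r1_{\partial\Lambda_L}.
\]
The matrix $h_L^{\rm op}-E$ is invertible. Indeed, a vector in its kernel vanishes on $\partial\Lambda_L$, as one sees by taking imaginary parts. The equation then forces it to vanish on the hyperplanes $x_1=L-1,L-2,\dots$ in turn. The Landauer-B\"uttiker formula \cite{AJPP,N} reads
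\begin{gather*}
G_\LB(L,\mu_l,\mu_r)=\frac1{\mu_r-\mu_l}\int_{\mu_l}^{\mu_r}\cD_\LB(L,E)\,\d E,\\
\cD_\LB(L,E)=\frac2\pi\,\Gamma_l\Gamma_r\sum_{y\in\partial\Lambda_L}|\la\delta_y,(h_L^{\rm op}-E)^{-1}\delta_0\ra|^2,
\end{gather*}
with $\cD_\LB=0$ outside $\Sigma_l\cap\Sigma_r$. We take these formulas as definitions.

For $\Gamma\ge0$ and a complex number $F$, put
\begin{equation}\label{eq:ell}
\ell_\Gamma(F)=\Im F-\Gamma|F|^2,\qquad\text{so that}\qquad4\Gamma\ell_\Gamma(F)=1-|1+2\i\Gamma F|^2 .
\end{equation}
Let $m_L(z)=\la\delta_0,(h_L^{\rm op}-z)^{-1}\delta_0\ra$, where $\sigma_{l/r}$ keep their values at $E$. The resolvent identity gives
\begin{equation}\label{eq:DL}
\cD_\LB(L,E)=\frac2\pi\,\Gamma_l\,\ell_{\Gamma_l}(m_L(E))\le\frac1{2\pi}.
\end{equation}

\subsection{The infinite sample}

When only the left lead is present and the sample is all of $\zz^d$, the role of $m_L$ is played by
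\[
m_\infty(z)=\la\delta_0,(h-\sigma_l1_{\{0\}}-z)^{-1}\delta_0\ra=\frac{G(0,0;z)}{1-\sigma_lG(0,0;z)},\qquad|m_\infty(z)|\le\Gamma_l^{-1}.
\]
By Fubini's theorem, for a.e.\ $E$ the limit $G(0,0;E+\i0)$ exists and is finite almost surely. For such $E\in\Sigma_l\cap\Sigma_r$ we define
\begin{equation}\label{eq:Dinf}
\cD_\infty(E)=\frac2\pi\,\Gamma_l\,\ell_{\Gamma_l}(m_\infty(E+\i0))=\frac2\pi\,\frac{\Gamma_l\Im G(0,0;E+\i0)}{|1-\sigma_lG(0,0;E+\i0)|^2}.
\end{equation}

We use one fact from the spectral theory of random operators. Jak\v si\'c and Last \cite{JL} proved that if the values of the potential are independent with absolutely continuous laws, and the cyclic subspaces of $\delta_x$ and $\delta_y$ are almost surely not orthogonal, then the spectral measures of $\delta_x$ and $\delta_y$ are almost surely equivalent. This applies to all $x,y$, since $\la\delta_x,h^n\delta_y\ra\ne0$ when $n$ is the graph distance from $x$ to $y$. Hence, almost surely and up to a null set,
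\begin{equation}\label{eq:JL}
\Sigma_\ac=\{E:\Im G(0,0;E+\i0)>0\}.
\end{equation}

\section{Local times and absorption}\label{sec:loc}

In this section $X\subset\Lambda$ are finite subsets of $\zz^d$, and $k=-\Delta+w'$ acts on $\ell^2(\Lambda)$ with Dirichlet boundary condition. The potential $w'$ is non-random and complex, with
\[
\Im w'\le0\ \text{ on }\Lambda,\qquad|w'|\le\|w\|_\infty+1\ \text{ on }X.
\]
No bound on $w'$ is assumed outside $X$. The disorder will be placed on $X$. We denote by $X^\circ$ the set of $x\in X$ all of whose neighbors in $\Lambda$ belong to $X$.

\subsection{The averaged resolvent}

Let $\theta:\rr\to[0,1]$ be smooth and even, and let $\Theta(p)=\int_0^p\theta$. On $L^2(\rr)$ consider
\[
A=-\i\partial_p-\i\theta(p),\qquad\phi(p)=(2\lambda^2/\pi)^{1/4}\e^{-\lambda^2p^2}.
\]
Let $\cK=L^2(\rr^X)$, and let $A_x$ be $A$ acting on the variable $p_x$. For $f\in L^2(\rr)$ write $f^X=\bigotimes_{x\in X}f$. An element of $\ell^2(\Lambda)\otimes\cK$ is a family $u=(u(x))_{x\in\Lambda}$ of vectors of $\cK$. Define
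\[
(\cH u)(x)=(ku)(x)+1_X(x)A_xu(x).
\]
This is a self-adjoint operator plus a bounded one, and $\Im\cH\le0$. So $\cH-z$ is invertible. If $(\cH-z)u=\Psi$, then
\begin{equation}\label{eq:flux}
\Im\la\Psi,u\ra=\Im z\,\|u\|^2+\sum_{x\in X}j_x-\sum_{x\in\Lambda}\Im w'(x)\,\|u(x)\|^2,
\end{equation}
where
\[
j_x=\la u(x),\theta(p_x)u(x)\ra
\]
is the flux absorbed at $x$. The antiunitary involution $(\cC u)(x,p)=\overline{u(x,-p)}$ satisfies $\cC\cH\cC=\cH^*$.

\begin{lemma}\label{repr}
For $a,b\in\ell^2(\Lambda)$,
\[
\big\la b\otimes(\e^{\Theta}\phi)^X,\,(\cH-z)^{-1}\,a\otimes(\e^{-\Theta}\phi)^X\big\ra=\EE\,\la b,(k+g1_X-z)^{-1}a\ra .
\]
\end{lemma}

\begin{proof}
For $t\ge0$ one has $(\e^{-\i tA}f)(p)=\e^{\Theta(p-t)-\Theta(p)}f(p-t)$. Hence
\[
\la\e^\Theta\phi,\e^{-\i tA}\e^{-\Theta}\phi\ra=\int\phi(p)\phi(p-t)\,\d p=\e^{-\lambda^2t^2/2}=\EE\,\e^{-\i tg(0)}.
\]
Expand $\e^{-\i t\cH}$ and $\e^{-\i t(k+g1_X)}$ in Dyson series with respect to the bounded operator $k$. Each matrix element becomes an integral over paths in $\Lambda$. A path which spends the total time $t_x$ at $x$ receives the factor $\prod_{x\in X}\e^{-\lambda^2t_x^2/2}$ in both expansions. The Laplace transform in $t$ gives the result.
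\end{proof}

\subsection{The absorption estimate}

Fix a smooth non-decreasing function $\vartheta$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\tau\ge1$ set $\theta_\tau(p)=\vartheta(|p|-\tau)$. In this subsection $\theta=\theta_\tau$, and
\begin{equation}\label{eq:u}
u=(\cH-z)^{-1}\,a\otimes\varphi^X,\qquad a\in\ell^2(\Lambda),\qquad\varphi\in\{\phi,\ \e^{-\Theta}\phi\}.
\end{equation}
In both cases $\varphi$ and $\e^\Theta\varphi$ are positive, are bounded by $\e^{|p|}\phi$, and are equal to $\phi$ on $[-\tau,\tau]$.

We first reduce the equation to a single site $x\in X$. Write $\cK=L^2(\rr)\otimes\cK'$, the first factor corresponding to $p_x$. The restriction $\cH'$ of $\cH$ to the sites of $\Lambda\setminus\{x\}$ does not involve $p_x$, so we regard it as an operator on $\ell^2(\Lambda\setminus\{x\})\otimes\cK'$. Let $e_x$ be the sum of $\delta_y$ over the neighbors $y\in\Lambda$ of $x$. Solving for $u$ on $\Lambda\setminus\{x\}$ and substituting in the equation at $x$, we obtain
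\begin{equation}\label{eq:schur}
(A_x-S)\,u(x)=\varphi\otimes\xi,\qquad S=z-w'(x)+\la e_x,(\cH'-z)^{-1}e_x\ra ,
\end{equation}
for some $\xi\in\cK'$. The bracket is taken in the spatial variable only, so that $S$ is a bounded operator on $\cK'$, with $\Im S\ge\Im z$. The right hand side of \eqref{eq:schur} is a product because the source in \eqref{eq:u} is a product.

View $u(x)$ as a $\cK'$-valued function $u(x,p)$ of $p=p_x$. Since $\|\e^{\i sS}\|\le\e^{-s\Im z}$ for $s\ge0$, the unique $L^2$ solution of \eqref{eq:schur} is
\begin{equation}\label{eq:duhamel}
u(x,p)=\i\int_{-\infty}^p\e^{\Theta(q)-\Theta(p)}\varphi(q)\,\e^{\i(p-q)S}\xi\,\d q .
\end{equation}

\begin{proposition}\label{observ}
There are $\tau_0\ge1$ and $C$, depending only on $d,\lambda,E_0,\|w\|_\infty$, such that for $\tau\ge\tau_0$ and $x\in X^\circ$ the vector \eqref{eq:u} satisfies
\[
\|u(x)\|^2+\|A_xu(x)\|^2\le\e^{C\tau}j_x .
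\]
\end{proposition}

\begin{proof}
{\it Step 1: $S$ is similar to an operator of bounded norm.} Let $f(p)=\e^{\Theta(p)-p}$. Then $\e^{-\tau-1}\le f\le\e^{\tau+1}$, and
\[
fAf^{-1}=-\i\partial_p-\i .
\]
Let $N$ be the set of neighbors of $x$ in $\Lambda$. Since $N\subset X$, we can define $J=\prod_{y\in N}f(p_y)$ on $\cK'$, and $\|J\|\|J^{-1}\|\le\e^{4d(\tau+1)}$. The operator $\cH''=J\cH'J^{-1}$ is obtained from $\cH'$ by replacing $A_y$ with $-\i\partial_{p_y}-\i$ for $y\in N$. Thus $\Im\cH''\le-1_N$, which implies $\|1_N(\cH''-z)^{-1}1_N\|\le1$. Therefore $\tilde S=JSJ^{-1}$ satisfies
\[
\|\tilde S\|\le R:=E_0+\|w\|_\infty+1+2d .
\]

{\it Step 2: the absorbed flux controls $\xi$.} Let $p\in[\tau+1,\tau+2]$. By \eqref{eq:duhamel},
\[
Ju(x,p)=\i\,\e^{-\Theta(p)}\e^{\i p\tilde S}\,\Phi_p\,J\xi,\qquad\Phi_p=\int_{-\infty}^p\e^{\Theta(q)}\varphi(q)\,\e^{-\i q\tilde S}\,\d q .
\]
We compare $\Phi_p$ with the Gaussian integral
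\[
\Phi=\int_\rr\phi(q)\,\e^{-\i q\tilde S}\,\d q=c_\lambda\exp\big(-\tilde S^2/4\lambda^2\big),\qquad c_\lambda>0 .
\]
One has $\|\Phi^{-1}\|\le c_\lambda^{-1}\e^{R^2/4\lambda^2}$. The two integrands agree on $[-\tau,\tau]$, so
\[
\|\Phi_p-\Phi\|\le2\int_{|q|>\tau}\e^{(R+1)|q|}\phi(q)\,\d q .
\]
Choose $\tau_0$ so that the right hand side is at most $\frac12c_\lambda\e^{-R^2/4\lambda^2}$ for $\tau\ge\tau_0$. Then $\|\Phi_p^{-1}\|\le C$. Moreover $\Theta(p)\le2$ and $\|\e^{-\i p\tilde S}\|\le\e^{R(\tau+2)}$. It follows that $\|\xi\|\le\e^{C\tau}\|u(x,p)\|$. Since $\theta=1$ on $[\tau+1,\tau+2]$, integration over this interval gives
\begin{equation}\label{eq:xi}
\|\xi\|^2\le\e^{C\tau}j_x .
\end{equation}

{\it Step 3: $\xi$ controls $u(x)$.} By \eqref{eq:duhamel}, $\|u(x,p)\|$ is at most $C\e^{-\Theta(p)}\|\xi\|$ for $p\ge0$, and at most $\|\xi\|\int_{-\infty}^p\e^{|q|}\phi(q)\,\d q$ for $p\le0$. As $\Theta(p)\ge\max(0,p-\tau-1)$ for $p\geq0$, we get $\|u(x)\|^2\le C\tau\|\xi\|^2$. Finally $A_xu(x)=Su(x)+\varphi\otimes\xi$, and $\|S\|\le R\,\e^{4d(\tau+1)}$ by Step 1. The result follows from \eqref{eq:xi}.
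\end{proof}

We shall work in two geometries:
\begin{enumerate}[(a)]
\item $X=\Lambda$;
\item $\Lambda=\Lambda_N$ and $X=\Lambda_N\setminus\Lambda_L$ with $N\ge L+2$, and $a=\delta_0$.
\end{enumerate}

\begin{lemma}\label{total}
In both geometries, for $\tau\ge\tau_0$,
\[
\sum_{x\in X}\|u(x)\|^2\le\e^{C\tau}\sum_{x\in X}j_x .
\]
\end{lemma}

\begin{proof}
In case (a), $X^\circ=X$. In case (b), a site $x\in X\setminus X^\circ$ has exactly one coordinate of modulus $L+1$. Let $x'$ be the neighbor of $x$ for which this coordinate has modulus $L+2$. Then $x'$ and all its neighbors in $\Lambda$ other than $x$ belong to $X^\circ$. The equation at $x'$ reads
\[
u(x)=(A_{x'}+w'(x')-z)\,u(x')-\sum_{y\in\Lambda,\ y\sim x',\ y\ne x}u(y).
\]
Proposition~\ref{observ} bounds each term on the right. Each $j_y$ is used a bounded number of times.
\end{proof}

The variable $p_x$ can only increase under the evolution. So, in contrast with Proposition~\ref{observ}, very little of the wave is found at $p_x\le-\tau$.

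\begin{lemma}\label{tail}
If $\varphi=\phi$, then for every $x\in X$ and $\tau\ge1$,
\[
\|1_{\{p_x\le-\tau\}}u(x)\|\le C\e^{-\lambda^2\tau^2}\|u(x)\| .
\]
\end{lemma}

\begin{proof}
Let $b=(S+\i)^{-1}\xi$. Pairing \eqref{eq:schur} with $\phi$ in the variable $p_x$ gives
\[
\xi=\la A^*\phi,u(x)\ra-S\la\phi,u(x)\ra .
\]
We have $\|(S+\i)^{-1}\|\le1$, $\|(S+\i)^{-1}S\|\le2$ and $\|A^*\phi\|\le\lambda+1$. Hence $\|b\|\le(\lambda+3)\|u(x)\|$. Next,
\[
(A_x-S)\big(u(x)+\phi\otimes b\big)=(A+\i)\phi\otimes b .
\]
Solving this equation as in \eqref{eq:duhamel}, we find for $p\le-1$
\[
\|u(x,p)\|\le\|b\|\Big(\phi(p)+\int_{-\infty}^p(1+2\lambda^2|q|)\,\phi(q)\,\d q\Big)\le C\e^{-\lambda^2p^2}\|b\| .\qedhere
\]
\end{proof}

\section{Disorder and absorbing potentials}\label{sec:harnack}

We keep the setting of Section~\ref{sec:loc}, now with $w'=w$ on $X$. In geometry (a), let $a$ be any real unit vector and let $\Gamma=0$. In geometry (b), let $\Gamma\ge0$ satisfy $\Im w'(0)\le-\Gamma$. Write $\ell=\ell_\Gamma$ and set
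\[
F_{\rm dis}=\EE\,\la a,(k+g1_X-z)^{-1}a\ra,\qquad F_{\rm abs}=\la a,(k-\i1_X-z)^{-1}a\ra .
\]

\begin{proposition}[Harnack inequality]\label{harnack}
In both geometries,
\[
C^{-1}\ell(F_{\rm abs})\le\ell(F_{\rm dis})\le C\,\ell(F_{\rm abs}),\qquad|F_{\rm dis}-F_{\rm abs}|\le C\,\ell(F_{\rm abs}).
\]
The constant depends only on $d,\lambda,E_0,\|w\|_\infty$. In particular, it does not depend on $\Lambda$, $X$, $a$, $\Gamma$, $\Im z$, or the values of $w'$ outside $X$.
\end{proposition}

We shall join $F_{\rm dis}$ to $F_{\rm abs}$ by a path of bounded length, in the following sense.

\begin{lemma}\label{path}
Let $F_t$ be a piecewise $C^1$ path with $\ell(F_t)>0$ and $|\dot F_t|\le\beta(t)\ell(F_t)$, and let $B=\int\beta(t)\,\d t$. Then for all $s,t$,
\[
\ell(F_t)\le\e^B\ell(F_s),\qquad|F_t-F_s|\le B\e^B\ell(F_s).
\]
\end{lemma}

\begin{proof}
One has $\frac{\d}{\d t}\ell(F_t)=\Im\big((1-2\i\Gamma\overline{F_t})\dot F_t\big)$, and $|1-2\i\Gamma\overline{F_t}|\le1$ by \eqref{eq:ell}. So $|\frac{\d}{\d t}\log\ell(F_t)|\le\beta(t)$, and both bounds follow.
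\end{proof}

\begin{proof}[Proof of Proposition~\ref{harnack}]
For a profile $\theta$ and $s\in[0,1]$ let
\[
u=(\cH-\i s1_X-z)^{-1}a\otimes\phi^X,\qquad F(\theta,s)=\la a\otimes\phi^X,u\ra .
\]
The results of Section~\ref{sec:loc} apply, with $w'$ replaced by $w'-\i s1_X$. By Lemma~\ref{repr}, $F(0,0)=F_{\rm dis}$. In geometry (b) we have $|F|\le\|u(0)\|$. Hence in both geometries \eqref{eq:flux} gives $\ell(F)>0$ and
\begin{equation}\label{eq:loss}
\ell(F)\ge\sum_{x\in X}j_x+s\sum_{x\in X}\|u(x)\|^2 .
\end{equation}
The vector $a\otimes\phi^X$ is invariant under $\cC$. So if $\theta$ and $s$ depend on a parameter,
\begin{equation}\label{eq:deriv}
\dot F=\i\sum_{x\in X}\big\la(\cC u)(x),\,(\dot\theta(p_x)+\dot s)\,u(x)\big\ra .
\end{equation}
The path has four pieces.

{\it (i) From $F(0,0)$ to $F(\theta_{\tau_0},0)$.} As $\tau\to\infty$, multiplication by $\theta_\tau$ tends strongly to zero, so $F(\theta_\tau,0)\to F(0,0)$. The function $\partial_\tau\theta_\tau$ is bounded and vanishes for $|p|<\tau$. Since $\cC$ reverses the sign of $p_x$, at each point of its support one of the two factors in \eqref{eq:deriv} is a value of $u(x)$ with $p_x\le-\tau$. Lemmas~\ref{tail} and \ref{total}, together with \eqref{eq:loss}, give for $\tau\ge\tau_0$
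\[
|\partial_\tau F|\le C\sum_{x\in X}\|1_{\{p_x\le-\tau\}}u(x)\|\,\|u(x)\|\le C\e^{C\tau-\lambda^2\tau^2}\,\ell(F).
\]
The coefficient is integrable over $[\tau_0,\infty)$.

{\it (ii) From $F(\theta_{\tau_0},0)$ to $F(\theta_{\tau_0},1)$.} By \eqref{eq:deriv}, Lemma~\ref{total} and \eqref{eq:loss},
\[
|\partial_sF|\le\sum_{x\in X}\|u(x)\|^2\le\e^{C\tau_0}\ell(F).
\]

{\it (iii) From $F(\theta_{\tau_0},1)$ to $F(0,1)$.} Take $\theta=t\,\theta_{\tau_0}$ with $t\in[0,1]$. Since $s=1$, \eqref{eq:deriv} and \eqref{eq:loss} give $|\partial_tF|\le\ell(F)$.

{\it (iv) From $F(0,1)$ to $F_{\rm abs}$.} Let $G_t=(k-\i1_X+tg1_X-z)^{-1}$, $v=G_ta$ and $F_t=\EE\,\la a,v\ra$. Then $F_0=F_{\rm abs}$, and $F_1=F(0,1)$ by Lemma~\ref{repr}. The matrix $G_t$ is symmetric, so Gaussian integration by parts gives
\[
\dot F_t=-\sum_{x\in X}\EE\big[g(x)v(x)^2\big]=2t\lambda^2\sum_{x\in X}\EE\big[G_t(x,x)v(x)^2\big].
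\]
For $x\in X$ we have $|G_t(x,x)|\le1$. As in \eqref{eq:loss}, $\ell(F_t)>0$ and $\ell(F_t)\ge\sum_{x\in X}\EE|v(x)|^2$. Thus $|\dot F_t|\le2\lambda^2\ell(F_t)$.

Lemma~\ref{path} now gives the result.
\end{proof}

\section{AC spectrum and Landauer conductance}\label{sec:main}

Fix $E\in\Sigma_l\cap\Sigma_r$ such that $G(0,0;E+\i0)$ exists and is finite almost surely, and take $E_0=|E|+1$. In this section $\ell=\ell_{\Gamma_l}$, and $\asymp$ denotes two-sided bounds with constants depending only on $d,\lambda,\|w\|_\infty,E$ and $\sigma_r$. Let $\cF_L$ be the $\sigma$-algebra generated by $g(x)$, $x\in\Lambda_L$, and set
\[
M_L=\EE\big[m_\infty(E+\i0)\,\big|\,\cF_L\big].
\]

\subsection{Leads and the averaged medium}

\begin{proposition}\label{leads}
Almost surely, for all $L\ge1$,
\[
\ell(m_L(E))\asymp\ell(M_L).
\]
\end{proposition}

In physical terms, $r=1+2\i\Gamma_lm_\infty(E+\i0)$ is the reflection coefficient of the infinite medium. By \eqref{eq:ell} and \eqref{eq:DL}, the proposition says that $\cD_\LB(L,E)\asymp1-|\EE[r\,|\,\cF_L]|^2$.

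\begin{proof}
Fix the values of $g$ on $\Lambda_L$. Let $z=E+\i\eta$ with $0<\eta\le1$, and let $N\ge L+2$. We apply Proposition~\ref{harnack} in geometry (b), with $\Gamma=\Gamma_l$ and
\[
w'=w+g1_{\Lambda_L}-\sigma_l1_{\{0\}}.
\]
This gives $\ell(F_{\rm dis})\asymp\ell(F_{\rm abs})$.

Next we compare $F_{\rm abs}$ with $m_L(z)$. Let $T=1_X\Delta1_{\Lambda_L}$, and let $k_X$ be the restriction of $k$ to $X$. Eliminating the sites of $X$,
\[
F_{\rm abs}=\la\delta_0,(h_L-\sigma_l1_{\{0\}}-B-z)^{-1}\delta_0\ra,\qquad B=T^*(k_X-\i-z)^{-1}T .
\]
Each site of $X$ has at most one neighbor in $\Lambda_L$. So $T^*T$ is diagonal, and $1_{\partial\Lambda_L}\le T^*T\le d\,1_{\partial\Lambda_L}$. The operator $k_X$ is self-adjoint with norm at most $2d+\|w\|_\infty$. Hence $B$ is a symmetric matrix supported on $\partial\Lambda_L$, with $\|B\|\le d$ and $\Im B\ge c\,1_{\partial\Lambda_L}$. For $t\in[0,1]$ put
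\[
B_t=(1-t)B+t\sigma_r1_{\partial\Lambda_L},\qquad v=(h_L-\sigma_l1_{\{0\}}-B_t-z)^{-1}\delta_0,\qquad F_t=v(0).
\]
Then $F_0=F_{\rm abs}$, $F_1=m_L(z)$, $\ell(F_t)>0$, and
\[
\ell(F_t)\ge\min(c,\Gamma_r)\,\|1_{\partial\Lambda_L}v\|^2,\qquad|\dot F_t|\le(d+|\sigma_r|)\,\|1_{\partial\Lambda_L}v\|^2 .
\]
By Lemma~\ref{path}, $\ell(F_{\rm abs})\asymp\ell(m_L(z))$. Thus $\ell(F_{\rm dis})\asymp\ell(m_L(z))$, uniformly in $N$ and $\eta$.

Finitely supported vectors form a core for $h$, so $h_N\to h$ in the strong resolvent sense. By bounded convergence, $F_{\rm dis}\to\EE[m_\infty(z)\,|\,\cF_L]$ as $N\to\infty$. Now let $\eta\to0$ along a sequence. Since $|m_\infty|\le\Gamma_l^{-1}$, these conditional expectations converge almost surely to $M_L$. Also $m_L(z)\to m_L(E)$, because $h_L^{\rm op}-E$ is invertible.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

The sequence $(M_L)$ is a bounded martingale, and it converges almost surely to $m_\infty(E+\i0)$. Proposition~\ref{leads}, together with \eqref{eq:DL} and \eqref{eq:Dinf}, gives \eqref{eq:main}.

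By Fubini's theorem, with probability one \eqref{eq:main} holds for a.e.\ $E\in\Sigma_l\cap\Sigma_r$. By \eqref{eq:Dinf} and \eqref{eq:JL}, the set of such energies where $\cD_\infty>0$ is $\Sigma_\ac\cap\Sigma_l\cap\Sigma_r$, up to a null set. This proves (1).

For (2), recall that an open interval meets ${\rm sp}_\ac(h)$ if and only if it meets $\Sigma_\ac$ in a set of positive measure. If $(\mu_l,\mu_r)$ does not, then $G_\LB(L,\mu_l,\mu_r)\to0$ by (1), \eqref{eq:DL} and dominated convergence. If it does, then $\liminf_LG_\LB(L,\mu_l,\mu_r)>0$ by (1) and Fatou's lemma. \hfill$\Box$

\section{Averaged Green function and density of states}\label{sec:dos}

Let $\cG_L(z)=\EE\,(h_L-z)^{-1}$, extended by zero outside $\Lambda_L$. By strong resolvent convergence, the matrix elements of $\cG_L(z)$ converge to those of $\cG(z)$.

\subsection{Proof of Theorem~\ref{dos} (1)}

Apply Proposition~\ref{harnack} in geometry (a), with $\Lambda=\Lambda_L$. The operator $k$ is self-adjoint with norm at most $2d+\|w\|_\infty$, so $c\le\Im F_{\rm abs}\le|F_{\rm abs}|\le1$. Hence, for every real unit vector $a\in\ell^2(\Lambda_L)$,
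\[
\Im\la a,\cG_L(z)a\ra\ge C^{-1},\qquad|\la a,\cG_L(z)a\ra|\le C .
\]
The matrix $\cG_L(z)$ is symmetric, so its real and imaginary parts are real symmetric matrices. The bounds therefore hold in the operator sense, and they persist as $L\to\infty$. \hfill$\Box$

\subsection{Dependence on the volume}

Set $D_L(y;z)=\cG_{2L}(y,0;z)-\cG_L(y,0;z)$. This function vanishes for $|y|>2L$.

\begin{proposition}\label{local}
For all $L\ge2$ and $y\in\zz^d$,
\[
|D_L(y;z)|\le\exp\Big(C\sqrt{\log L}-L\,\e^{-C\sqrt{\log L}}\Big).
\]
\end{proposition}

\begin{proof}
We use the exact representation of Lemma~\ref{repr}, with $\theta=\theta_\tau$, $\varphi=\e^{-\Theta}\phi$ and
\[
\tau=\tau_0+\lambda^{-1}\sqrt{\log|\Lambda_{2L}|}.
\]
Then
\[
\|\varphi\|^2\le1+\int_{|p|>\tau}\e^{2|p|}\phi(p)^2\,\d p\le1+C\e^{-\lambda^2\tau^2}\le1+\frac{C}{|\Lambda_{2L}|}.
\]
So $\|\varphi^Y\|\le C$ for every $Y\subset\Lambda_{2L}$. For $K\in\{L,2L\}$, let $\cH_K$ be the operator of Section~\ref{sec:loc} with $X=\Lambda=\Lambda_K$ and $w'=w$. For $y\in\Lambda_K$ put
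\[
u_{K,y}=(\cH_K-z)^{-1}\delta_y\otimes\varphi^{\Lambda_K}.
\]
By Lemma~\ref{total} and \eqref{eq:flux}, $\|u_{K,y}\|^2\le C\e^{C\tau}\|u_{K,y}\|$. Thus
\begin{equation}\label{eq:norm}
\|u_{K,y}\|\le\e^{C\tau}.
\end{equation}

Let $u=u_{L,0}$ and $Q_r=\sum_{|x|>r}\|u(x)\|^2$. For $r\ge1$, pair the equation for $u$ with $1_{\{|x|>r\}}u$ and take imaginary parts. This gives
\[
\sum_{|x|>r}j_x\le\sum_{\substack{x\sim x'\\|x|=r,\ |x'|=r+1}}\|u(x)\|\,\|u(x')\|\le d\,(Q_{r-1}-Q_{r+1}).
\]
By Proposition~\ref{observ}, $Q_{r+1}\le Q_r\le\e^{C\tau}(Q_{r-1}-Q_{r+1})$. Hence $Q_{r+1}\le(1+\e^{-C\tau})^{-1}Q_{r-1}$. Iterating and using \eqref{eq:norm},
\begin{equation}\label{eq:Q}
Q_{L-1}^{1/2}\le\exp\big(C\tau-L\,\e^{-C\tau}\big).
\end{equation}

Let $v=u\otimes\varphi^{\Lambda_{2L}\setminus\Lambda_L}$, extended by zero to the sites of $\Lambda_{2L}\setminus\Lambda_L$, and let $T=1_{\Lambda_{2L}\setminus\Lambda_L}\Delta1_{\Lambda_L}$. Then
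\[
u_{2L,0}-v=(\cH_{2L}-z)^{-1}Tv,\qquad\|Tv\|\le CQ_{L-1}^{1/2}.
\]
For $y\in\Lambda_{2L}$, pair this identity with $\delta_y\otimes(\e^\Theta\phi)^{\Lambda_{2L}}=\cC(\delta_y\otimes\varphi^{\Lambda_{2L}})$. By Lemma~\ref{repr} and the relation $\la\e^\Theta\phi,\varphi\ra=1$, we obtain
\[
D_L(y;z)=\la\cC u_{2L,y},Tv\ra .
\]
The result follows from \eqref{eq:norm}, \eqref{eq:Q} and the bound $\tau\le C\sqrt{\log L}$.
\end{proof}

\subsection{Proof of Theorem~\ref{dos} (2)}

In a finite volume the averaged resolvent is entire. Indeed, the mean of $g$ over $\Lambda_L$ is a Gaussian variable of variance $\lambda^2/|\Lambda_L|$, independent of the deviations from this mean, and it enters $h_L$ as a multiple of the identity. Hence $\|\EE\,\e^{-\i th_L}\|\le\e^{-\lambda^2t^2/2|\Lambda_L|}$. The formula
\[
\cG_L(z)=\i\int_0^\infty\e^{\i zt}\,\EE\,\e^{-\i th_L}\,\d t
\]
then defines an entire function. With $\rho=|\Lambda_{2L}|^{-1/2}$, it shows that
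\begin{equation}\label{eq:strip}
|D_L(y;\zeta)|\le C\rho^{-1}\qquad\text{for }\Im\zeta\ge-\rho .
\end{equation}

Let $\Im z>0$ and $|z|\le E_0$. Consider the three discs with center $z+\i\rho/2$ and radii $\rho/2$, $\rho$ and $3\rho/2$. On the smallest one, Proposition~\ref{local} (with $E_0+1$ in place of $E_0$) gives $|D_L|\le C_\delta\exp(-L^{1-\delta})$ for every $\delta\in(0,1)$. On the largest one \eqref{eq:strip} holds. Since $\log(3/2)/\log3>1/3$, Hadamard's three circles theorem gives
\[
|D_L|\le C_\delta\,\rho^{-1}\exp(-L^{1-\delta}/3)
\]
on the middle disc. This disc contains the disc of radius $\rho/2$ around $z$. By Cauchy's estimate,
\[
|\partial_z^nD_L(y;z)|\le C_\delta\,n!\,(CL^{d/2})^{n+1}\exp(-L^{1-\delta}/3).
\]
Now write
\[
\cG(y,0;z)=\cG_2(y,0;z)+\sum_{j\ge1}D_{2^j}(y;z).
\]
The first term is entire, with bounds uniform in $w$, and it vanishes for $|y|>2$. In the sum only the terms with $2^{j+1}\ge|y|$ are present. Summing the last estimate, with $\delta/2$ in place of $\delta$, proves (2) for $\cG(y,0;z)$. The constants depend on $w$ only through a bound on $\|w\|_\infty$, so the general case follows by translation.

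By (2), every derivative of $\cG(x,x;z)$ is bounded on bounded subsets of the upper half-plane. So $\cG(x,x;\cdot)$ extends to a $C^\infty$ function on the closed half-plane. By Stieltjes inversion, the averaged spectral measure of $\delta_x$ has the $C^\infty$ density $\pi^{-1}\Im\cG(x,x;E+\i0)$. This density is strictly positive by (1). \hfill$\Box$

\begin{thebibliography}{BJLP2}
\bibitem[AJPP]{AJPP} W. Aschbacher, V. Jak\v si\'c, Y. Pautrat, C.-A. Pillet: Transport properties of quasi-free fermions. J. Math. Phys. {\bf 48}, 032101 (2007).
\bibitem[Av]{Av} A. Avila: On the Kotani-Last and Schr\"odinger conjectures. J. Amer. Math. Soc. {\bf 28}, 579--616 (2015).
\bibitem[BCKP]{BCKP} A. Bovier, M. Campanino, A. Klein, J. F. Perez: Smoothness of the density of states in the Anderson model at high disorder. Commun. Math. Phys. {\bf 114}, 439--461 (1988).
\bibitem[BJLP]{BJLP} L. Bruneau, V. Jak\v si\'c, Y. Last, C.-A. Pillet: Conductance and absolutely continuous spectrum of 1D samples. arXiv:1504.07285.
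\bibitem[BJLP2]{BJLP2} L. Bruneau, V. Jak\v si\'c, Y. Last, C.-A. Pillet: What is the absolutely continuous spectrum? arXiv:1602.01893.
\bibitem[BJP]{BJP} L. Bruneau, V. Jak\v si\'c, C.-A. Pillet: Landauer-B\"uttiker formula and Schr\"odinger conjecture. Commun. Math. Phys. {\bf 319}, 501--513 (2013).
\bibitem[BST]{BST} B. Berm\'udez-C\'ardenas, C. Sadel, A. Taarabt: Multiplicity criteria for the absolutely continuous spectrum of finite hopping Hermitian operators. arXiv:2611.24407.
\bibitem[CFS]{CFS} F. Constantinescu, J. Fr\"ohlich, T. Spencer: Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice. J. Stat. Phys. {\bf 34}, 571--596 (1984).
\bibitem[CK]{CK} M. Campanino, A. Klein: A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model. Commun. Math. Phys. {\bf 104}, 227--241 (1986).
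\bibitem[DKM]{DKM} D. R. Dolai, M. Krishna, A. Mallick: Regularity of the density of states of random Schr\"odinger operators. Commun. Math. Phys. {\bf 378}, 299--328 (2020).
\bibitem[DPS]{DPS} M. Disertori, H. Pinson, T. Spencer: Density of states for random band matrices. Commun. Math. Phys. {\bf 232}, 83--124 (2002).
\bibitem[Ho]{Ho} J. S. Howland: Perturbation theory of dense point spectra. J. Funct. Anal. {\bf 74}, 52--80 (1987).
\bibitem[JL]{JL} V. Jak\v si\'c, Y. Last: Spectral structure of Anderson type Hamiltonians. Invent. Math. {\bf 141}, 561--577 (2000).
\bibitem[KS]{KS} A. Klein, A. Speis: Smoothness of the density of states in the Anderson model on a one-dimensional strip. Ann. Phys. {\bf 183}, 352--398 (1988).
\bibitem[Ll]{Ll} P. Lloyd: Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states. J. Phys. C {\bf 2}, 1717--1725 (1969).
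\bibitem[Mo]{Mo} A. Mookerjee: A new formalism for the study of configuration-averaged properties of disordered systems. J. Phys. C {\bf 6}, L205 (1973).
\bibitem[N]{N} G. Nenciu: Independent electron model for open quantum systems: Landauer-B\"uttiker formula and strict positivity of the entropy production. J. Math. Phys. {\bf 48}, 033302 (2007).
\bibitem[OA1]{OA1} OpenAI: Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, github.com/openai/math (2026).
\bibitem[OA2]{OA2} OpenAI: Pure-point spectrum for the two-dimensional Anderson model at every positive disorder. Preprint, github.com/openai/math (2026).
\bibitem[Sa]{Sa} C. Sadel: Transfer matrices for discrete Hermitian operators and absolutely continuous spectrum. arXiv:1903.10114.
\bibitem[Sab]{Sab} C. Sabot: On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential. arXiv:2611.27863.
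\bibitem[ST]{ST} B. Simon, M. Taylor: Harmonic analysis on ${\rm SL}(2,\rr)$ and smoothness of the density of states in the one-dimensional Anderson model. Commun. Math. Phys. {\bf 101}, 1--19 (1985).
\bibitem[We]{We} F. Wegner: Bounds on the density of states in disordered systems. Z. Phys. B {\bf 44}, 9--15 (1981).
\end{thebibliography}
\end{document}
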